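# Sparse Linear Optimization in $\widetilde O(n^{17/8})$ Arithmetic Operations via Rescaled Level Sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider linear optimization problems (LPs) with $n$ variables and a sparse constraint matrix. First-order methods exploit sparsity, but their iteration counts depend on the geometry of the primal-dual level sets. Interior-point methods are insensitive to this geometry, but their best bounds for general sparse LPs are no smaller than the cost of multiplying two dense $n\times n$ matrices. We show that an LP with $N\ge n$ nonzeros can be solved to accuracy $\varepsilon$ in $\widetilde O\big((nN+n^{3/2}N^{5/8})\ln(1/\varepsilon)\big)$ expected arithmetic operations, with no assumption on conditioning, degeneracy or sparsity pattern. For $N=O(n)$ the exponent is $17/8=2.125$, and fast matrix multiplication is not used. For $N\ge n^{4/3}$ the bound matches that of the conjugate gradient method for one linear system, up to logarithmic factors. The main ingredient is a first-order method adapted to the shape of a rescaled level set. With it, $O(\ln(1/\varepsilon))$ matrix factorizations and $O(n^{2/3}\ln(1/\varepsilon))$ back-solves suffice for any LP. The operation bound extends to second-order cone problems. All results are for exact arithmetic.

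## 1. Introduction, and preview of main results

We study the primal-dual pair of linear optimization problems

$$\min_x\ c^\top x\ \ \text{s.t.}\ Ax=b,\ x\ge0, \qquad\qquad \max_{y,s}\ b^\top y\ \ \text{s.t.}\ A^\top y+s=c,\ s\ge0, \tag{LP}$$

where $A\in\mathbb R^{m\times n}$ and $m\le n$. Throughout, $N:=n+\mathsf{nnz}(A)$. In large applications $N$ is often a small multiple of $n$.

Two families of methods compete on such instances. An interior-point method (IPM) needs $O(\sqrt n\ln(1/\varepsilon))$ iterations, and each one solves a system with a new matrix $AW^2A^\top$, where $W$ is diagonal. Factoring this matrix generally destroys sparsity. A first-order method such as the restarted primal-dual hybrid gradient method (rPDHG) [2] spends only $O(N)$ operations per iteration, but may need very many iterations. Xiong and Freund [29] bound this number in terms of the geometry of the primal-dual level sets, which can be arbitrarily unfavorable. They ask whether linear transformations that improve the geometry can lead to better algorithms.

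For linear equations there is a method with both advantages. In exact arithmetic, the conjugate gradient method (CG) terminates in $O(nN)$ operations whatever the conditioning. To our knowledge nothing comparable is known for LP. Running CG inside an IPM costs about $n^{3/2}N$ operations, which is worse than the best dense methods even when $N=O(n)$.

This leads to two questions. How much progress can a first-order method make after a single rescaling? And can rescaled first-order steps solve sparse LPs faster than dense linear algebra does?

### 1.1. The shape of a rescaled level set

Following [29], let $\mathcal W_\delta$ be the set of feasible pairs $(x,s)$ with $x^\top s\le\delta$. Let $D_\delta$ be its diameter, and let $r_\delta$ be the largest value of the smallest coordinate of one of its points. The bounds for rPDHG in [29] are linear in $D_\delta/r_\delta$.

Rescaling at a point of the central path reduces this ratio to $O(n)$ for the corresponding level set [28]. Diagonal rescaling cannot do better in general. If there are no equations and $c>0$, then $D_\delta\ge\delta/\min_ic_i$ and $r_\delta\le\delta/\sum_ic_i$, so the ratio is at least $n$ for every $c$. An analysis through $D_\delta/r_\delta$ therefore gives order $n$ iterations per rescaling.

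The diameter omits useful information. If the central point is rescaled to $x=s=\mathbf 1$, then every feasible pair satisfies $x^\top s=\mathbf 1^\top(x+s)-n$. Hence $\mathcal W_n$ lies in an $\ell_1$ ball of radius $2n$. Each of its points has at most $2n/t$ coordinates above $t$, and the remaining coordinates have Euclidean norm $O(\sqrt{nt})$.

This suggests treating the large coordinates explicitly, at one back-solve each, and leaving the rest to a first-order method. The cost $n/t+\sqrt{nt}$ is of order $n^{2/3}$ when $t=n^{1/3}$. Two obstacles must be overcome. The large coordinates are not known in advance. Also, an inaccurate and infeasible first-order iterate must be converted into a point from which the process can be repeated.

### 1.2. Preview of the main computational guarantees

We call $(x,y,s)$ an *$\varepsilon$-solution* if $x\ge0$, $s\ge0$, and

$$\|Ax-b\|_1+\|A^\top y+s-c\|_1+|c^\top x-b^\top y|\le\varepsilon. \tag{1.1}$$

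In this preview, $\widetilde O(\cdot)$ hides powers of $\ln n$, and the magnitudes of the data and of an optimal solution are absorbed into $\ln(1/\varepsilon)$.

**Main Result 1** (Informal version of Theorem 4.1). *An $\varepsilon$-solution of any LP that has an optimal solution can be computed in*

$$\widetilde O\Big(\big(nN+n^{3/2}N^{5/8}\big)\ln\frac1\varepsilon\Big)$$

*expected arithmetic operations.*

Table 1 compares this with earlier bounds. Here $\omega$ is the exponent of matrix multiplication. With the estimate $\omega<2.372$ of [1], the gain is almost $n^{1/4}$. A gain remains under any estimate of $\omega$ above $17/8$.

| Method | Operations | Fast matrix multiplication |
|---|---|---|
| IPM with partial updating [26] | $n^3$ | no |
| IPM with CG | $n^{5/2}$ | no |
| IPM with inverse maintenance [18] | $n^{5/2}$ | yes |
| Stochastic and robust IPMs [7, 12] | $n^{\omega}$ at best | yes |
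| Main Result 1 | $n^{17/8}$ | no |

*Table 1. Bounds for $N=O(n)$ and $m=\Theta(n)$, omitting logarithmic factors.*

Measured in matrix-vector products, Main Result 1 costs at most $\widetilde O(n^{9/8})$ products per digit of accuracy. When $N\ge n^{4/3}$ it costs $\widetilde O(n)$ products per digit. Neither the level-set geometry nor the condition number of $A$ appears. Corollary 4.2 gives the same bound, with more logarithmic factors, for second-order cone problems.

The main step is the following tradeoff, which does not involve sparsity. A *back-solve* is the solution of one system with a matrix $AW^2A^\top$ that has already been factored.

**Main Result 2** (Informal version of Theorem 3.1). *For any $1\le\phi\le\sqrt n$, an LP can be solved with*

$$O\Big(\phi\ln\frac1\varepsilon\Big)\ \text{factorizations}\qquad\text{and}\qquad O\Big(\frac{n^{2/3}}{\phi^{1/3}}\ln\frac1\varepsilon\Big)\ \text{back-solves}.$$

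The choice $\phi=\sqrt n$ gives the classical IPM bound. The choice $\phi=1$ needs only logarithmically many factorizations, and improves on the order $n$ iterations of Section 1.1.

To pass from Main Result 2 to Main Result 1, we replace factorization by a block Krylov representation of the inverse. When $N=O(n)$, this representation costs $\widetilde O(n^2)$ to build and $\widetilde O(n^{3/2})$ to apply. The total $\phi n^2+n^{13/6}\phi^{-1/3}$ is smallest at $\phi=n^{1/8}$.

These are bounds on arithmetic operations, as are the other entries of Table 1 and the classical bound for CG. Block Krylov representations are numerically ill-conditioned, and we do not claim the same bound on bit operations. We have not optimized the absolute constants.

### 1.3. Other related work

Reusing a factorization over several IPM steps goes back to Karmarkar [13]. Nesterov and Nemirovsky [22] combined outdated Hessians with gradient and CG iterations. Central-path rescaling for rPDHG is due to Xiong and Freund [28]. Bounds below those of Table 1 are known when $m\ll n$ [27] or when the sparsity pattern has small treewidth [8]. We assume neither.

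The closest precedent for the exponent $2/3$ is the work of Karmarkar, O'Carroll and Sidford [14]. They solve matrix games with $\widetilde O(\varepsilon^{-2/3})$ matrix-vector products by building a partial model of the matrix; see [16] for lower bounds. Our Theorem 3.2 follows the same principle. Its model is a principal submatrix, and the arithmetic between products is small enough for Main Result 1. Its proof uses the inexact acceleration of Monteiro and Svaiter [20], the momentum damping of Carmon et al. [6], and an inner loop in the spirit of gradient sliding [17].

The representation of the inverse in Section 4.1 is due to Eberly, Giesbrecht, Giorgi, Storjohann and Villard [9, 10]. We include a proof for the positive definite case. For sparse linear *systems*, the matrix multiplication barrier was broken in the bit model by Peng and Vempala [24], and Kelner [15] recently matched the CG bound in that model. Bit complexity and working space for LP are studied in [11] and [19].

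### 1.4. Notation and model of computation

The norm $\|\cdot\|$ is Euclidean, and $\|z\|_M^2:=z^\top Mz$. Products, quotients and square roots of vectors are taken componentwise, and $\mathbf 1$ is the vector of ones. For an index set $S$, $u_S$ is a subvector and $Q_{SS}$ is a principal submatrix. We assume $n\ge2$.

An *operation* is an exact addition, subtraction, multiplication, division, comparison or square root of real numbers. In Section 4 we also draw random integers of $O(\ln n)$ bits.

## 2. Preliminaries: a wide neighborhood, and the rescaled subproblem

In Sections 2 and 3 we assume that $A$ has full row rank and that a suitable starting point is given. Both assumptions are removed in Section 4.2. A pair $(x,s)$ is *strictly feasible* if $x>0$, $s>0$, $Ax=b$, and $s\in c+\operatorname{Im}(A^\top)$.

### 2.1. The neighborhood

**Definition 2.1.** For $\mu>0$ and $1\le k\le n$, let $\mathcal N(\mu,k)$ be the set of strictly feasible pairs for which $v:=\sqrt{xs/\mu}$ satisfies

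$$v\ge\tfrac12\mathbf 1\qquad\text{and}\qquad\|v-\mathbf 1\|^2\le k .$$

Measuring proximity through $v$ is standard [25]. Here $k$ may be as large as $n$. Every pair in $\mathcal N(\mu,k)$ has duality gap

$$x^\top s=\mu\|v\|^2\le\mu(\sqrt n+\sqrt k)^2\le4n\mu. \tag{2.1}$$

We will use the classical fact that if a strictly feasible pair exists, then for every $\mu>0$ there is a strictly feasible pair with $xs=\mu\mathbf 1$, called the *central point* [25].

### 2.2. Rescaling

Fix $(x,s)\in\mathcal N(\mu,k)$ and let $W:=\operatorname{diag}(\sqrt{x/s})$. We describe any other pair $(x',s')$ by $u=(p,q)\in\mathbb R^{2n}$, where

$$x'=\sqrt\mu\,W(v+p),\qquad s'=\sqrt\mu\,W^{-1}(v+q). \tag{2.2}$$

The current pair corresponds to $u=0$, and $x's'/\mu=(v+p)(v+q)$. We regard $u$ as $n$ *blocks* $u_i=(p_i,q_i)$.

Let $P:=I-WA^\top(AW^2A^\top)^{-1}AW$ be the orthogonal projection onto $\operatorname{Null}(AW)$, and define

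$$Q(p,q):=\big((I-P)p,\ Pq\big).$$

Then $Q$ is an orthogonal projection, and $(x',s')$ satisfies the primal and dual equations if and only if $Qu=0$. A product with $Q$ takes two back-solves and $O(N)$ further operations. For any $u$, writing $Qu=(r^p,r^q)$, we have

$$p^\top q=(r^p)^\top q+p^\top r^q\le\|Qu\|\,\|u\|. \tag{2.3}$$

In particular $p^\top q=0$ when $Qu=0$.

### 2.3. The subproblem

The requirement $x_i's_i'\ge\mu$ is a convex constraint on block $i$. We impose it through a polygonal inner approximation, so that projections can be computed exactly. Set $\eta:=10^{-5}$ and $h:=\eta/n$, and define

$$G:=\operatorname{conv}\big\{(a,1/a),\,(1/a,a):\ a\in\{1,1+h,1+2h,\dots\},\ a\le2k+2\big\}+\mathbb R^2_+ .$$

Every $(a,a')\in G$ has positive entries and $aa'\ge1$, and hence $a+a'\ge2$.

The set $G$ is the epigraph of a convex piecewise linear function $\psi$ whose $O(nk)$ breakpoints are given by a formula. Projecting $(a_0,a_0')$ onto $G$ amounts to minimizing the convex function $(a-a_0)^2+\max\{\psi(a)-a_0',0\}^2$. Bisection over the breakpoints does this in $O(\ln n)$ operations.

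Define

$$J(u):=\sum_{i=1}^n v_i\big((v_i+p_i)+(v_i+q_i)-2\big),\qquad \mathcal U:=\{u:\ (v_i+p_i,\,v_i+q_i)\in G\ \text{ for all } i\}.$$

When $Qu=0$, the function $J$ equals the duality gap divided by $\mu$, plus a constant. On $\mathcal U$ each of its terms is nonnegative. The subproblem is

$$\min_u\ F(u):=\chi(u)+\tfrac12\|Qu\|^2,\qquad \chi(u):=\begin{cases}\frac\eta k J(u)&\text{if }u\in\mathcal U,\\ +\infty&\text{otherwise.}\end{cases} \tag{2.4}$$

The function $\chi$ is a sum of functions of single blocks, and the proximal map of each is one projection onto $G$. Since $J$ is coercive on $\mathcal U$, the minimum in (2.4) is attained.

## 3. Complexity of the rescaled first-order method

Algorithm 1 is the outer method. We call each pass through its loop a *phase*. The subroutine is Algorithm 2 of Section 3.2.

> **Algorithm 1: Rescaled first-order method**
>
> **Input:** an integer $t\ge1$ with $k:=t^3\le n$, a pair $(x,s)\in\mathcal N(\mu,k)$, and $\varepsilon>0$. Set $\gamma:=\frac18\sqrt{k/n}$.
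>
> **While** $4n\mu>\varepsilon$:
> 1. Form $v$ and $W$, and factor $AW^2A^\top$.
> 2. Apply Algorithm 2 to (2.4), obtaining $u$.
> 3. Replace $(x,s)$ by the pair that corresponds to $\frac12(u-Qu)$ under (2.2).
> 4. Replace $\mu$ by $\mu/(1+\gamma)^2$.
>
> **Output:** $(x,s)$.

### 3.1. Computational guarantee

**Theorem 3.1.** *Suppose that $A$ has full row rank and that Algorithm 1 starts in $\mathcal N(\mu_0,k)$, with $0<\varepsilon\le n\mu_0$. Then it returns a strictly feasible pair with $x^\top s\le\varepsilon$ after*

$$O\Big(\sqrt{\frac nk}\,\ln\frac{4n\mu_0}{\varepsilon}\Big)$$

*phases. Each phase uses one factorization, $O(k^{2/3})$ back-solves and products with $A$ and $A^\top$, and $O\big((nk^{2/3}+k^{7/3})\ln n\big)$ further operations.*

Main Result 2 follows by taking $k$ to be the largest perfect cube that does not exceed $n/\phi^2$. The algorithm is deterministic, and the way back-solves are performed is left open. The last operation count matters in Section 4, where it must not exceed the cost of the factorization.

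### 3.2. A first-order method for problems with few large coordinates

In this subsection $Q$ may be any orthogonal projection on $\mathbb R^{2n}$, and $\chi(u)=\sum_i\chi_i(u_i)$ may be any sum of proper closed convex functions of single blocks. Let $F:=\chi+\frac12\|Q\cdot\|^2$.

The method maintains a growing set $S$ of *heavy* blocks and stores $Q_{SS}$ explicitly. The other blocks are *light*. Set $\lambda:=1/(2t^2)$, and let $M$ be the diagonal matrix with entries $\lambda$ on heavy blocks and $1$ on light blocks. Heavy blocks thus take much longer steps.

> **Algorithm 2: Accelerated method with heavy blocks**
>
> **Initialize** $S:=\emptyset$, $\Gamma:=0$, and $u:=z:=0$.
>
> **Repeat** $T:=\lceil(608+18/\eta)t^2\rceil$ times:
> 1. Let $a>0$ solve $a^2=\Gamma+a$, and set $\tilde u:=(\Gamma u+az)/(\Gamma+a)$.
> 2. Compute $u'$ and $g$ from $\tilde u$ as in Lemma 3.3, and set $z':=z-aM^{-1}g$.
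> 3. Let $\theta$ be the largest number in $[0,1]$ for which all light coordinates of $(1-\theta)z+\theta z'$ lie in $[-t,t]$.
> 4. Update simultaneously
> $$u\leftarrow\frac{(1-\theta)\Gamma u+\theta(\Gamma+a)u'}{\Gamma+\theta a},\qquad z\leftarrow(1-\theta)z+\theta z',\qquad\Gamma\leftarrow\Gamma+\theta a .$$
> 5. Add to $S$ each light block $i$ with $\|z_i\|_\infty=t$, and extend $Q_{SS}$ using two products with $Q$ per new block.
>
> **Output:** $u$.

After step 5, all light coordinates of $z$ lie strictly between $-t$ and $t$. Hence $\theta>0$ in every iteration, and step 4 is well defined.

**Theorem 3.2.** *Let $t\ge1$ be an integer and $k=t^3$. Suppose that $F$ has a minimizer $u^\star$ with*

$$z^\top u^\star\le8k\|z\|_\infty+5\sqrt k\,\|z\|\qquad\text{for all }z\in\mathbb R^{2n}. \tag{3.1}$$

*Then $|S|\le608t^2$ throughout Algorithm 2, and its output satisfies $F(u)\le F(u^\star)+\eta^2$. The algorithm uses $O(t^2)$ products with $Q$, $O(nt^2+t^5\ln(2t))$ proximal maps of single blocks, and $O(nt^2+t^7\ln(2t))$ further operations.*

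Condition (3.1) says that $u^\star$ is the sum of a vector of $\ell_1$ norm at most $8k$ and a vector of Euclidean norm at most $5\sqrt k$. Taking $z=u^\star$ gives

$$\|u^\star\|\le13k. \tag{3.2}$$

Using only (3.2), the usual accelerated method would need order $k$ products with $Q$. Theorem 3.2 needs order $k^{2/3}$.

We first describe step 2.

**Lemma 3.3.** *Given $\tilde u$, $S$ and $Q_{SS}$, one can compute $u'$ and $g$ such that*

$$F(u)\ge F(u')+g^\top(u-\tilde u)+\tfrac12\|g\|^2_{M^{-1}}\qquad\text{for all }u. \tag{3.3}$$

*This takes two products with $Q$, $O(n+|S|\,t\ln(2t))$ proximal maps of single blocks, and $O(n+|S|^2t\ln(2t))$ further operations.*

*Proof.* We treat the heavy blocks first. Consider

$$\Phi(u_S):=\chi_S(u_S)+\tfrac12\|Q(u_S,\tilde u_{S^c})\|^2+\tfrac\lambda2\|u_S-\tilde u_S\|^2 .$$

Its smooth part is $\lambda$-strongly convex and has the $2$-Lipschitz gradient

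$$(Q\tilde u)_S+(Q_{SS}+\lambda I)(u_S-\tilde u_S).$$

Once $Q\tilde u$ is known, this gradient costs $O(|S|^2)$ operations. Let $\hat u$ minimize $\Phi$, and let $\rho:=\|\tilde u_S-\hat u\|$.

One proximal gradient step of size $1/2$ from $\tilde u_S$ gives a point $u^0$ with $\Phi(u^0)-\Phi(\hat u)\le\rho^2$ and $\|u^0-\hat u\|\le\rho$. From $u^0$ we run the accelerated proximal gradient method for strongly convex problems. By [3, Theorem 10.42], its iterates satisfy

$$\Phi(u^j)-\Phi(\hat u)\le\big(1-\sqrt{\lambda/2}\big)^j\Big(\Phi(u^0)-\Phi(\hat u)+\tfrac\lambda2\|u^0-\hat u\|^2\Big).$$

By strong convexity, $j=\lceil2t\ln(2048t^6)\rceil$ steps give $\|u^j-\hat u\|\le\lambda\rho/8$.

Let $u'_S$ be the result of one more proximal gradient step from $u^j$. Then $\|u'_S-\hat u\|\le\lambda\rho/8$, and

$$e:=(2I-Q_{SS}-\lambda I)(u^j-u'_S)\in\partial\Phi(u'_S).$$

We have $\|e\|\le2\|u^j-u_S'\|\le\lambda\rho/2$. The displacement $d:=\tilde u_S-u'_S$ satisfies $\|d\|\ge\rho/2$, so $\|e\|\le\lambda\|d\|$. Put $g_S:=e+\lambda d$. Squaring the inequality $\|g_S-\lambda d\|\le\lambda\|d\|$ gives

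$$g_S^\top d\ge\frac1{2\lambda}\|g_S\|^2. \tag{3.4}$$

We now treat the light blocks. Let $\bar u:=(u'_S,\tilde u_{S^c})$, and set

$$u'_{S^c}:=\operatorname{prox}_{\chi_{S^c}}\big(\tilde u_{S^c}-(Q\bar u)_{S^c}\big),\qquad g_{S^c}:=\tilde u_{S^c}-u'_{S^c}.$$

On both groups of blocks, the construction gives $g-Q\bar u\in\partial\chi(u')$. Write $f:=\frac12\|Q\cdot\|^2$, whose gradient is $1$-Lipschitz. For any $u$, convexity of $f$ and $\chi$ yields

$$\begin{aligned}F(u)&\ge f(\bar u)+(Q\bar u)^\top(u'-\bar u)+\chi(u')+g^\top(u-u')\\&\ge F(u')-\tfrac12\|u'-\bar u\|^2+g^\top(u-u').\end{aligned}$$

Finally, $\|u'-\bar u\|=\|g_{S^c}\|$ and

$$g^\top(u-u')=g^\top(u-\tilde u)+\|g_{S^c}\|^2+g_S^\top d .$$

Together with (3.4), these give (3.3). The only products with $Q$ are $Q\tilde u$ and $Q\bar u$. ∎

The proof of Theorem 3.2 uses a single potential function to bound both the error and the number of heavy blocks. A block that becomes heavy although it is small in $u^\star$ permanently uses up a part of this potential.

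*Proof of Theorem 3.2.* Let $F^\star:=F(u^\star)$. Define $\bar z$ blockwise as follows. For a light block, $\bar z_i=z_i$. For a heavy block, $\bar z_i$ is the value that $z_i$ had when $i$ entered $S$. Thus

$$\|\bar z\|_\infty\le t\qquad\text{and}\qquad\|\bar z\|^2\ge t^2|S|. \tag{3.5}$$

Consider

$$E:=\Gamma\,(F(u)-F^\star)+\frac{1-\lambda}2\|\bar z-u^\star\|^2+\frac\lambda2\|z-u^\star\|^2,$$

where the first term is zero when $\Gamma=0$. We claim that $E$ never increases.

Step 5 does not change $E$. While $S$ is fixed, $E$ differs by a constant from $\Gamma(F(u)-F^\star)+\frac12\|z-u^\star\|_M^2$. Apply (3.3) at the current iterate $u$ with weight $\Gamma$, and at $u^\star$ with weight $a$. Since $(\Gamma+a)\tilde u=\Gamma u+az$ and $\Gamma+a=a^2$, we obtain

$$\begin{aligned}(\Gamma+a)(F(u')-F^\star)&\le\Gamma(F(u)-F^\star)+a\,g^\top(z-u^\star)-\tfrac{a^2}2\|g\|^2_{M^{-1}}\\&=\Gamma(F(u)-F^\star)+\tfrac12\|z-u^\star\|_M^2-\tfrac12\|z'-u^\star\|_M^2 .\end{aligned}$$

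So $E$ does not increase when $\theta=1$. For general $\theta$, the new value of $(\Gamma,\Gamma u,z)$ is a convex combination of its values for $\theta=0$ and $\theta=1$. Convexity of $F$ and of $\|\cdot\|_M^2$ then proves the claim.

Initially $E=\frac12\|u^\star\|^2$. Expanding $\|\bar z-u^\star\|^2$ and dropping the last term of $E$, we find that at all times

$$\Gamma(F(u)-F^\star)+(1-\lambda)\Big(\tfrac12\|\bar z\|^2-\bar z^\top u^\star\Big)\le\frac\lambda2\|u^\star\|^2\le43t^4,$$

where the last inequality uses (3.2). By (3.1) and (3.5),

$$\bar z^\top u^\star\le8kt+25k+\tfrac14\|\bar z\|^2\le33t^4+\tfrac14\|\bar z\|^2 .$$

Since $\frac12\le1-\lambda\le1$, it follows that

$$\Gamma(F(u)-F^\star)+\tfrac18\|\bar z\|^2\le76t^4. \tag{3.6}$$

Now (3.5) gives $|S|\le608t^2$. Every iteration with $\theta<1$ adds a block to $S$, so at least $18t^2/\eta$ iterations have $\theta=1$. Each of those increases $\sqrt\Gamma$ by at least $1/2$, because $\sqrt{\Gamma+a}=a\ge\sqrt\Gamma+\frac12$. Hence at termination $\Gamma\ge81t^4/\eta^2$, and (3.6) gives $F(u)-F^\star\le\eta^2$.

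The operation counts follow from Lemma 3.3, because $T$ and $|S|$ are both $O(t^2)$. ∎

### 3.3. Properties of the rescaled level sets

We return to the subproblem (2.4) at a pair $(x,s)\in\mathcal N(\mu,k)$. The first lemma makes precise the shape described in Section 1.1.

**Lemma 3.4.** *Every $u\in\mathcal U$ with $J(u)\le2k$ satisfies (3.1), and hence (3.2), with $u$ in place of $u^\star$.*

*Proof.* Let $e_i:=(v_i+p_i)+(v_i+q_i)-2\ge0$. Since $v_i\ge\frac12$, we have $\sum_ie_i\le4k$.

Let $a$ be either entry of $(v_i+p_i,v_i+q_i)$. The other entry is at least $1/a$, so $(a-1)^2\le e_ia$. This implies $|a-1|\le e_i+\sqrt{e_i}$. Therefore

$$\max\{|p_i|,|q_i|\}\le e_i+\sqrt{e_i}+|v_i-1| .$$

For any $z$, the Cauchy–Schwarz inequality now gives

$$z^\top u\le2\|z\|_\infty\cdot4k+\sqrt2\,\|z\|\,(2\sqrt k+\sqrt k)\le8k\|z\|_\infty+5\sqrt k\,\|z\| .\qquad∎$$

**Lemma 3.5.** *The optimal value of (2.4) is at most $\eta+\eta^2$.*

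*Proof.* Let $u^c=(p,q)$ correspond to the central point for $\mu$. Then $Qu^c=0$, so $p^\top q=0$. Also $(v+p)(v+q)=\mathbf 1$. Summing the last identity gives $v^\top(p+q)=n-\|v\|^2$, and therefore

$$J(u^c)=n+\|v\|^2-2\,\mathbf 1^\top v=\|v-\mathbf 1\|^2\le k .$$

Each term of $J(u^c)$ is nonnegative and $v_i\ge\frac12$. Thus each pair $(v_i+p_i,v_i+q_i)$ has the form $(a,1/a)$ or $(1/a,a)$ with $1\le a\le2k+2$.

Round each $a$ down to the grid that defines $G$. This produces a point $u\in\mathcal U$, does not increase $J$, and moves each coordinate by at most $h$. Consequently

$$F(u)\le\eta+\tfrac12\|u-u^c\|^2\le\eta+nh^2\le\eta+\eta^2.\qquad∎$$

The next lemma shows that constant accuracy in (2.4) is enough. Averaging with the current point keeps every coordinate away from zero, so the remaining infeasibility can be projected out safely.

**Lemma 3.6.** *Suppose that $F(u)\le\eta+2\eta^2$. Then the pair $(x^+,s^+)$ that corresponds to $\frac12(u-Qu)$ is strictly feasible, and $v^+:=\sqrt{x^+s^+/\mu}$ satisfies*

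$$v^+\ge\tfrac12\mathbf 1\qquad\text{and}\qquad\|v^+-\mathbf 1\|\le\tfrac34\sqrt k .$$

*Proof.* Write $u=(p,q)$ and $Qu=r=(r^p,r^q)$. Both terms of $F$ are nonnegative, so

$$J(u)\le(1+2\eta)k\qquad\text{and}\qquad\|r\|\le1/200 .$$

Lemma 3.4 gives $\|u\|\le13k$, and then (2.3) gives $p^\top q\le0.065k$.

Consider first the midpoint $\tilde x:=v+p/2$, $\tilde s:=v+q/2$, and let $\tilde v:=\sqrt{\tilde x\tilde s}$. The geometric mean is concave and $(v+p)(v+q)\ge\mathbf 1$. Hence

$$\tilde v\ge\tfrac12(v+\mathbf 1)\ge\tfrac34\mathbf 1 .$$

It follows that

$$\|\tilde v-\mathbf 1\|^2=\tilde x^\top\tilde s-2\,\mathbf 1^\top\tilde v+n\le\tilde x^\top\tilde s-\mathbf 1^\top v=\tfrac12J(u)+\tfrac14p^\top q\le0.52k. \tag{3.7}$$

In rescaled variables, the new pair is $(\tilde x-r^p/2,\ \tilde s-r^q/2)$. It satisfies the equations because $Q(u-Qu)=0$.

Let $\varrho_i:=\max\{|r^p_i|,|r^q_i|\}$, so that $\|\varrho\|\le1/200$. Since $\tilde x_i$ and $\tilde s_i$ are at least $v_i/2\ge1/4$, each of them changes by a relative amount of at most $2\varrho_i\le0.01$. The new pair is therefore positive, and

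$$|v_i^+-\tilde v_i|\le2\varrho_i\tilde v_i .$$

This gives $v_i^+\ge\frac12$. By (3.7) we have $\|\tilde v\|_\infty\le2\sqrt k$, and so

$$\|v^+-\mathbf 1\|\le\sqrt{0.52k}+0.02\sqrt k\le\tfrac34\sqrt k.\qquad∎$$

### 3.4. Completing the proof of Theorem 3.1

*Proof of Theorem 3.1.* Suppose that a phase starts in $\mathcal N(\mu,k)$. By Lemma 3.5, a minimizer $u^\star$ of (2.4) has $J(u^\star)\le(1+\eta)k$. By Lemma 3.4 it satisfies (3.1). Theorem 3.2 then shows that step 2 returns $u$ with $F(u)\le\eta+2\eta^2$, so Lemma 3.6 applies.

Step 4 multiplies $v^+$ by $1+\gamma$, which preserves the lower bound $\frac12$. Since $\gamma\le\frac18$ and $\gamma\sqrt n=\frac18\sqrt k$,

$$\|(1+\gamma)v^+-\mathbf 1\|\le(1+\gamma)\tfrac34\sqrt k+\gamma\sqrt n\le\tfrac{31}{32}\sqrt k .$$

Thus the next phase also starts in the neighborhood. The number of phases follows from the update of $\mu$, and the final gap follows from (2.1).

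The cost of a phase is given by Theorem 3.2 with $t=k^{1/3}$. Each product with $Q$ takes two back-solves, and each proximal map of a block takes $O(\ln n)$ operations. ∎

## 4. Complexity of sparse linear optimization

We now state the formal version of Main Result 1. It requires neither full row rank nor strictly feasible points.

**Theorem 4.1.** *Suppose that the entries of $A$, $b$, $c$ have absolute value at most $U\ge1$. Suppose also that (LP) has an optimal solution $(x^\star,y^\star,s^\star)$ whose entries have absolute value at most a given number $R\ge1$. Let $0<\varepsilon<1$ and $\Lambda:=\ln(nRU/\varepsilon)$. Then a randomized algorithm computes an $\varepsilon$-solution in*

$$O\Big(\big(nN+n^{3/2}N^{5/8}\big)\,\Lambda\ln^2n\Big)$$

*expected operations, storing $\widetilde O(n\sqrt N)$ numbers. Its output is always correct.*

For $N=O(n)$ the storage is $\widetilde O(n^{3/2})$, which is less than the size of one dense triangular factor. The theorem has the following consequence for conic problems, proved in Appendix A.

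**Corollary 4.2.** *In (LP), replace $x\ge0$ and $s\ge0$ by $x\in K$ and $s\in K$, where $K$ is a product of nonnegative rays and second-order cones of any dimensions. Suppose that there is a feasible $(x^\star,y^\star,s^\star)$ with zero duality gap, and let $U$, $R$, $\Lambda$ be as in Theorem 4.1. Then a triple that satisfies (1.1), with $x$ and $s$ within distance $\varepsilon$ of $K$, can be computed in $(nN+n^{3/2}N^{5/8})\,\Lambda^{O(1)}$ expected operations.*

### 4.1. Solving many systems with one sparse matrix

Let $Z$ be the $d\times d$ lower shift matrix, and define $\nabla X:=X-ZXZ^\top$. A *generator of length $\alpha$* for $X$ is a pair of $d\times\alpha$ matrices $Y_1,Y_2$ with $\nabla X=Y_1Y_2^\top$. We use the following classical result, which needs only the fast Fourier transform and ordinary elimination.

**Lemma 4.3** (Morf [21]; Bitmead and Anderson [5]; see [23, Chapter 5]). *Given a generator of length $\alpha$ for a $d\times d$ matrix $X$, in $O(\alpha^2d\ln^2(2d))$ operations one can either detect that a leading principal minor of $X$ vanishes, or compute a representation of $X^{-1}$. The representation has $O(\alpha d)$ entries, and multiplies $X^{-1}$ by a vector in $O(\alpha d\ln(2d))$ operations.*

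The next lemma is the construction of [9, 10], specialized to positive definite matrices.

**Lemma 4.4.** *Let $B$ be a symmetric positive definite matrix of order at most $n$ that can be multiplied by a vector in $O(N)$ operations, where $n\le N=O(n^2)$. After $O(nN\ln^2n)$ expected operations of preprocessing, any system with matrix $B$ can be solved exactly in $O(n\sqrt N\ln n)$ operations. The storage is $\widetilde O(n\sqrt N)$.*

*Proof.* Let $\beta:=\lceil\sqrt N\rceil$, $\ell:=\lceil n/\beta\rceil$, and $d:=\beta\ell=O(n)$. Pad $B$ with an identity matrix so that it has order $d$. Let $V\in\mathbb R^{d\times\beta}$ consist of $\ell$ stacked copies of $I_\beta$. For scalars $\delta_1,\dots,\delta_\ell$, define

$$\Delta:=\operatorname{diag}(\delta_1I_\beta,\dots,\delta_\ell I_\beta),\qquad\tilde B:=\Delta B\Delta,\qquad \mathcal K:=[V,\ \tilde BV,\ \dots,\ \tilde B^{\ell-1}V].$$

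*Step 1: $\mathcal K$ is nonsingular with probability at least $1/2$.* The determinant of $\mathcal K$ is a polynomial in $\delta_1,\dots,\delta_\ell$ of degree at most $d^2$. We show by induction on $\ell$ that it is not identically zero.

For $\ell=1$ we have $\mathcal K=I$. For $\ell>1$, set $\delta_\ell=0$. Then

$$\mathcal K=\begin{pmatrix}V'&\tilde B'\mathcal K'\\ I_\beta&0\end{pmatrix},$$

where the primed matrices are built from the leading principal submatrix of $B$ of order $d-\beta$. That submatrix is positive definite. Hence $\det\mathcal K=\pm\det\tilde B'\,\det\mathcal K'$ is a nonzero polynomial.

Choose the $\delta_j$ independently and uniformly from $\{1,\dots,2d^2\}$. By the Schwartz–Zippel lemma, $\det\mathcal K\ne0$ with probability at least $1/2$. In that case $H:=\mathcal K^\top\tilde B\mathcal K$ is nonsingular, and

$$B^{-1}=\Delta\,\mathcal K\,H^{-1}\mathcal K^\top\Delta. \tag{4.1}$$

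*Step 2: preprocessing $H$.* For $0\le i,j<\ell$, the $(i,j)$ block of $H$ is $V^\top\tilde B^{i+j+1}V$. All distinct blocks are obtained from $2\ell\beta$ products with $\tilde B$, in $O(nN)$ operations.

Reverse the order of the block columns of $H$. Then group rows and columns by their position within a block. The resulting matrix $\mathcal T$ is a $\beta\times\beta$ array of $\ell\times\ell$ Toeplitz matrices. Products with $\mathcal T$ or $\mathcal T^\top$ therefore cost $O(\beta d\ln n)$ operations.

Moreover, $\nabla\mathcal T$ and $\nabla(\mathcal T^\top)$ vanish outside $\beta$ rows and $\beta$ columns, so both matrices have explicit generators of length $2\beta$. With $e_d$ the last unit vector, the identity $Z^\top Z=I-e_de_d^\top$ gives

$$\nabla(\mathcal T^\top\mathcal T)=\nabla(\mathcal T^\top)\,\mathcal T+Z\mathcal T^\top Z^\top\,\nabla\mathcal T-Z\mathcal T^\top e_de_d^\top\mathcal TZ^\top .$$

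Thus $O(\beta)$ products with $\mathcal T^\top$ yield a generator of length $4\beta+1$ for $\mathcal T^\top\mathcal T$.

Apply Lemma 4.3 to $\mathcal T^\top\mathcal T$, at a cost of $O(\beta^2d\ln^2n)=O(nN\ln^2n)$ operations. If $\mathcal K$ is nonsingular, this matrix is positive definite and the computation succeeds. Otherwise the failure is detected, and we draw $\Delta$ again.

*Step 3: solving a system.* We evaluate (4.1), using $\mathcal T^{-1}=(\mathcal T^\top\mathcal T)^{-1}\mathcal T^\top$ to apply $H^{-1}$. The matrix $\mathcal K$ is never stored. A product with $\mathcal K^\top$, or with $\mathcal K$ by Horner's rule, takes at most $\ell$ products with $\tilde B$. The total cost is

$$O(\ell N+\beta d\ln n)=O(n\sqrt N\ln n).$$

Only $\widetilde O(\beta d)$ numbers are stored at any time. ∎

### 4.2. Proof of Theorem 4.1

We first solve a problem for which a starting point is explicit.

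**Lemma 4.5.** *Let $C$ have $O(n)$ rows and columns and $O(N)$ nonzeros, where $n\le N=O(n^2)$. Suppose that $Cz=f$ has a solution with $0\le z\le\mathbf 1$, and let $\mu_0:=1+\|f-\frac12C\mathbf 1\|$. For $0<\varepsilon<1$, a point $0\le z\le\mathbf 1$ with $\|Cz-f\|_1\le\varepsilon$ can be computed in*

$$O\Big(\big(nN+n^{3/2}N^{5/8}\big)\ln\frac{n\mu_0}\varepsilon\,\ln^2n\Big)$$

*expected operations, with storage $\widetilde O(n\sqrt N)$.*

*Proof.* Consider the LP

$$\min\ \mathbf 1^\top(\xi+\xi')\quad\text{s.t.}\quad Cz+\xi-\xi'=f,\quad z+z'=\mathbf 1,\quad z,z',\xi,\xi'\ge0. \tag{4.2}$$

Its optimal value is $0$. Its constraint matrix has full row rank because of the columns of $\xi$ and $z'$. It has $n'=O(n)$ variables and $O(N)$ nonzeros.

Let $g:=f-\frac12C\mathbf 1$. Start from

$$z=z'=\tfrac12\mathbf 1,\qquad\xi=\mu_0\mathbf 1+\tfrac12g,\qquad\xi'=\mu_0\mathbf 1-\tfrac12g,$$

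with multipliers $0$ for the first group of equations and $-2\mu_0\mathbf 1$ for the second. The dual slacks are $2\mu_0$ for $z$ and $z'$, and $1$ for $\xi$ and $\xi'$. The entries of $v$ are therefore $1$ or $\sqrt{1\pm g_i/(2\mu_0)}$. It follows that $v\ge\frac12\mathbf 1$ and $\|v-\mathbf 1\|^2\le\frac12$. This pair lies in $\mathcal N(\mu_0,k)$ for every admissible $k$.

Run Algorithm 1 with the largest integer $t$ such that $t^3\le n'$ and $t^4\le N$. Use Lemma 4.4 in place of factorization. The lemma applies because a product with the normal matrix consists of two sparse products and one diagonal scaling.

By Theorem 3.1, one phase costs

$$O\big(nN\ln^2n+t^2\,n\sqrt N\ln n+(nt^2+t^7)\ln n\big)$$

expected operations. Since $t^2\le\sqrt N$ and $t^7\le n'N$, this is $O(nN\ln^2n)$. The number of phases is

$$O\Big(\sqrt{\frac{n'}{t^3}}\,\ln\frac{n\mu_0}\varepsilon\Big)=O\Big(\Big(1+\frac{n^{1/2}}{N^{3/8}}\Big)\ln\frac{n\mu_0}\varepsilon\Big).$$

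The product of these two bounds is the stated cost. The matrix $Q_{SS}$ has $O(t^4)=O(N)$ entries, so the storage is dominated by that of Lemma 4.4.

At termination the duality gap of (4.2) is at most $\varepsilon$. Hence

$$\|Cz-f\|_1\le\mathbf 1^\top(\xi+\xi')\le\varepsilon.\qquad∎$$

*Proof of Theorem 4.1.* The optimal solution satisfies

$$Ax=b,\qquad A^\top y+s=c,\qquad c^\top x-b^\top y=0,$$

and lies in the box $x,s\in[0,R]^n$, $y\in[-R,R]^m$. Map this box onto the unit box by shifting and scaling each coordinate. The equations become $Cz=f$, where $C$ has $O(n)$ rows and columns and $O(N)$ nonzeros. The residual $\|Cz-f\|_1$ equals the left side of (1.1). Finally, $\mu_0=O(n^2RU)$, so Lemma 4.5 completes the proof. ∎

## 5. Summary and research directions

A rescaled primal-dual level set can have diameter of order $n$, but each of its points has few large coordinates. We have used this property to reduce the duality gap by a constant factor with $O(1)$ factorizations and $O(n^{2/3})$ back-solves. Combined with a block Krylov representation of the inverse, the resulting tradeoff solves sparse LPs in $\widetilde O(n^{17/8}\ln(1/\varepsilon))$ arithmetic operations, whatever the geometry of the original instance.

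Several questions remain open.

**1. Matching CG for all sparsity levels.** Theorem 4.1 gives $\widetilde O(nN)$ operations per digit when $N\ge n^{4/3}$. For $N=O(n)$ a factor $n^{1/8}$ remains. It would disappear if a back-solve cost $\widetilde O(n^{4/3})$ operations after $\widetilde O(n^2)$ preprocessing.

**2. Bit complexity.** Kelner's algorithm [15] shows that the CG bound for a single system survives in finite precision. A finite-precision version of Lemma 4.4, which handles many right-hand sides, is the main missing ingredient for a corresponding result on LP.

**3. Semidefinite cones.** Lemma 3.4 has a natural counterpart in terms of eigenvalues. However, a heavy eigenvector interacts with a whole row of the matrix variable, so treating it explicitly appears to need many back-solves. We do not know whether the exponent $2/3$ is attainable there.

**4. Use in first-order solvers.** Algorithm 2 needs only one sparse factorization and a small dense matrix, and its rule for selecting heavy coordinates is simple. It would be useful to learn whether a similar rule speeds up rescaled rPDHG in practice.

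## Appendix A. Proof of Corollary 4.2

We use the polyhedral approximation of Ben-Tal and Nemirovski [4], keeping track of its sparsity and of constraint violations.

A constraint $\|(x_1,\dots,x_j)\|\le x_0$ is equivalent to a chain of at most $j$ constraints of the form $\sqrt{a^2+a'^2}\le r$, in which the new variables bound partial norms. At $x^\star$ and $s^\star$ these variables can be taken in $[0,R]$.

Fix an integer $\nu\ge1$ and let $\vartheta_j:=\pi/2^{j+1}$. The sines and cosines of these angles can be computed with square roots. Replace each constraint $\sqrt{a^2+a'^2}\le r$ by the following linear system in variables $\xi_j,\zeta_j\in[0,R]$:

$$\begin{aligned}&\xi_0\ge|a|,\qquad\zeta_0\ge|a'|,\\&\xi_j=\xi_{j-1}\cos\vartheta_j+\zeta_{j-1}\sin\vartheta_j,\qquad\zeta_j\ge|\zeta_{j-1}\cos\vartheta_j-\xi_{j-1}\sin\vartheta_j|\qquad(1\le j\le\nu),\\&\xi_\nu\le r,\qquad\zeta_\nu\le2^{1-\nu}R .\end{aligned}$$

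Suppose that $\sqrt{a^2+a'^2}\le r\le R$, and take equality in the first two lines. Then $(\xi_j,\zeta_j)$ has norm $\sqrt{a^2+a'^2}$ and polar angle in $[0,\vartheta_j]$ for every $j$. The last line therefore holds, and the system is feasible.

Conversely, suppose that every constraint of the system is violated by at most $\delta$. Rotations preserve norms, so

$$\|(\xi_{j-1},\zeta_{j-1})\|\le\|(\xi_j,\zeta_j)\|+2\delta\qquad(1\le j\le\nu).$$

It follows that

$$\sqrt{a^2+a'^2}\le r+2^{1-\nu}R+(2\nu+4)\delta .$$

These errors at most add along the chains. Hence $\nu=O(\Lambda)$ and $\delta=\varepsilon/\Theta(n\nu)$ suffice to place $x$ and $s$ within distance $\varepsilon$ of $K$.

Convert the inequalities to equations using slack variables in $[0,3R]$, and append the three groups of equations from the proof of Theorem 4.1. The result is a feasible system in box-constrained variables. It has $O(n\Lambda)$ rows and columns, $O(N\Lambda)$ nonzeros, and entries bounded by $O(RU)$. After mapping the box onto the unit box, Lemma 4.5 with tolerance $\delta$ gives the stated bound. ∎

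## References

[1] J. Alman, R. Duan, V. Vassilevska Williams, Y. Xu, Z. Xu, R. Zhou. More asymmetry yields faster matrix multiplication. *SODA*, 2025.

[2] D. Applegate, O. Hinder, H. Lu, M. Lubin. Faster first-order primal-dual methods for linear programming using restarts and sharpness. *Math. Programming* 201, 2023.

[3] A. Beck. *First-Order Methods in Optimization*. SIAM, 2017.

[4] A. Ben-Tal, A. Nemirovski. On polyhedral approximations of the second-order cone. *Math. Oper. Res.* 26, 2001.

[5] R. Bitmead, B. Anderson. Asymptotically fast solution of Toeplitz and related systems of linear equations. *Linear Algebra Appl.* 34, 1980.

[6] Y. Carmon, D. Hausler, A. Jambulapati, Y. Jin, A. Sidford. Optimal and adaptive Monteiro–Svaiter acceleration. *NeurIPS*, 2022.

[7] M. Cohen, Y. T. Lee, Z. Song. Solving linear programs in the current matrix multiplication time. *J. ACM* 68, 2021.

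[8] S. Dong, Y. T. Lee, G. Ye. A nearly-linear time algorithm for linear programs with small treewidth. *STOC*, 2021.

[9] W. Eberly, M. Giesbrecht, P. Giorgi, A. Storjohann, G. Villard. Solving sparse rational linear systems. *ISSAC*, 2006.

[10] W. Eberly, M. Giesbrecht, P. Giorgi, A. Storjohann, G. Villard. Faster inversion and other black box matrix computations using efficient block projections. *ISSAC*, 2007.

[11] M. Ghadiri, R. Peng, S. Vempala. The bit complexity of efficient continuous optimization. *FOCS*, 2023.

[12] S. Jiang, Z. Song, O. Weinstein, H. Zhang. A faster algorithm for solving general LPs. *STOC*, 2021.

[13] N. Karmarkar. A new polynomial-time algorithm for linear programming. *Combinatorica* 4, 1984.

[14] I. Karmarkar, L. O'Carroll, A. Sidford. Solving matrix games with near-optimal matvec complexity. Preprint, 2026.

[15] J. Kelner. Solving linear systems in $\widetilde O(mn\log\frac\kappa\epsilon)$ bit operations. arXiv:2609.38101, 2026.

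[16] G. Kornowski, O. Shamir. The oracle complexity of simplex-based matrix games: linear separability and Nash equilibria. *COLT*, 2025.

[17] G. Lan, Y. Ouyang. Accelerated gradient sliding for structured convex optimization. *Comput. Optim. Appl.* 82, 2022.

[18] Y. T. Lee, A. Sidford. Efficient inverse maintenance and faster algorithms for linear programming. *FOCS*, 2015.

[19] Y. Liu, H.-A. Nguyen, J. Yang. Numerical linear algebra in linear space. arXiv:2507.02433, 2025.

[20] R. Monteiro, B. Svaiter. An accelerated hybrid proximal extragradient method for convex optimization and its implications to second-order methods. *SIAM J. Optim.* 23, 2013.

[21] M. Morf. Doubling algorithms for Toeplitz and related equations. *ICASSP*, 1980.

[22] Yu. Nesterov, A. Nemirovsky. Acceleration and parallelization of the path-following interior point method for a linearly constrained convex quadratic problem. *SIAM J. Optim.* 1, 1991.

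[23] V. Pan. *Structured Matrices and Polynomials: Unified Superfast Algorithms*. Birkhäuser, 2001.

[24] R. Peng, S. Vempala. Solving sparse linear systems faster than matrix multiplication. *SODA*, 2021.

[25] C. Roos, T. Terlaky, J.-Ph. Vial. *Theory and Algorithms for Linear Optimization: An Interior Point Approach*. Wiley, 1997.

[26] P. Vaidya. An algorithm for linear programming which requires $O(((m+n)n^2+(m+n)^{1.5}n)L)$ arithmetic operations. *Math. Programming* 47, 1990.

[27] J. van den Brand, Y. T. Lee, Y. P. Liu, T. Saranurak, A. Sidford, Z. Song, D. Wang. Minimum cost flows, MDPs, and $\ell_1$-regression in nearly linear time for dense instances. *STOC*, 2021.

[28] Z. Xiong, R. M. Freund. The role of level-set geometry on the performance of PDHG for conic linear optimization. arXiv:2406.01942, 2024.

[29] Z. Xiong, R. M. Freund. Level-set geometry and the theoretical performance of PDHG for conic linear optimization. arXiv:2609.19097, 2026.
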